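# From measurable to smooth rigidity in the Zimmer program

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zimmer's program predicts that a volume-preserving action of a higher-rank lattice is algebraic on an open dense set. This was recently proved for real-analytic actions. We prove it for $C^\infty$ actions, in every dimension, when the action is ergodic, its derivative cocycle is irreducible, and one element has no zero Lyapunov exponent. No uniform hyperbolicity and no topological hypothesis is needed. The main tool is an automatic smoothness theorem for measurable equivariant maps from a torus, which does not use higher rank. As applications, we describe the positive-entropy part of smooth actions of lattices in $\mathrm{SL}(n,\mathbb R)$ on $n$-manifolds, and we solve the problem of Katok and Rodriguez Hertz on $C^\infty$ actions of $\mathrm{SL}(n,\mathbb Z)$ on $\mathbb T^n$.

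## 1. Introduction

### 1.1. Previous results

Zimmer [Z] asked whether ergodic volume-preserving actions of higher-rank lattices are algebraic. The blow-up examples of Katok and Lewis [KL] show that one can expect this only on an open dense set.

*Real-analytic actions.* Katok and Rodriguez Hertz [KR1] obtained such a classification for analytic actions of $\mathrm{SL}(n,\mathbb Z)$ on $\mathbb T^n$ with standard homotopy data. They posed the differentiable case as an open problem. Rodriguez Hertz and Wang have now classified all analytic actions preserving an ergodic volume [RW1], and analytic actions of lattices in $\mathrm{SL}(n,\mathbb R)$ on $n$-manifolds [RW2]. In these works the open set comes from the convergence of a formal linearization. The corresponding linearization statement is false in general for $C^\infty$ actions [CG].

*Smooth actions.* Smooth classifications are known under uniform hypotheses, such as an Anosov element or partial hyperbolicity; see [BRW1, DSVX, LM] and their references. Without uniform hypotheses, the best result I know is that of Brown and Lee [BL], which builds on [KR3]. For lattices in $\mathrm{SL}(n,\mathbb R)$ acting on $n$-manifolds with positive metric entropy, they obtain a *measurable* conjugacy to an affine action. It extends to a continuous map on an open set.

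### 1.2. New results

Let $G$ be the group of real points of a connected, simply connected, semisimple real algebraic group whose simple factors have real rank at least $2$. Let $\Gamma<G$ be an irreducible lattice. Suppose $\Gamma$ acts by $C^\infty$ diffeomorphisms on a closed $d$-manifold $M$ and preserves an ergodic probability $\mu$.

Cocycle superrigidity [FMa] gives a representation $\pi$ of $G$ on $V=\mathbb R^d$, unique up to conjugacy, and measurable frames $\psi_x:V\to T_xM$ such that
$$D_x\gamma\circ\psi_x=\psi_{\gamma x}\circ\pi(\gamma)c(\gamma,x).\tag{1.1}$$
Here $c$ takes values in a compact group commuting with $\pi(G)$. Consider the weights of $\pi$ for a maximal split torus. Call $\pi$ **sum-free** if no weight is the sum of two weights, possibly equal. In particular, $0$ is then not a weight.

**Theorem A.** *Suppose $\mu$ is absolutely continuous and $\pi$ is sum-free. Then $\mu$ is carried by finitely many disjoint open sets $U_i$, permuted transitively by $\Gamma$, and there is a $C^\infty$ diffeomorphism*
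$$(\mathbb T^d\setminus Z)/F\longrightarrow U_1$$
*with the following properties.*

1. *$Z$ is a finite union of cosets of proper subtori. It is finite if $\pi$ is irreducible.*
2. *$F$ is a finite group of affine maps acting freely on $\mathbb T^d\setminus Z$.*
3. *Every element of the stabilizer of $U_1$ is induced by an affine automorphism of $\mathbb T^d$, and Haar measure corresponds to the normalization of $\mu|_{U_1}$.*

*The representation $\pi$ is sum-free whenever $TM$ has no nontrivial proper measurable invariant subbundle and some element of $\Gamma$ has no zero Lyapunov exponent.*

If $\mu$ is a smooth volume, then $\bigcup U_i$ is dense, as Zimmer's program predicts. The set $Z$ cannot be omitted [KL].

The passage from a measurable model to a smooth one works for many more groups, including nonabelian free subgroups of $\mathrm{SL}(2,\mathbb Z)$. Let $\Gamma$ be any group with a finite symmetric generating set $S\ni e$. Put $\gamma_t=s_t\cdots s_1$, where the $s_i$ are independent and uniform in $S$. Suppose $\Gamma$ acts smoothly on a closed manifold $M\subset\mathbb R^N$. An invariant probability $\mu$ is **expanding on average** if, for some $k$,
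$$\int \inf_{w\in T_xM,\ |w|=1}\mathbb E\log|D_x\gamma_k\,w|\;d\mu(x)>0.\tag{E}$$
This is an integrated condition, with no uniformity in $x$.

**Theorem B.** *Let $\Gamma$ act on $X=\mathbb T^d$, with Haar measure $m$, through $\rho:\Gamma\to\mathrm{SL}(d,\mathbb Z)$. Assume that the Zariski closure of $\rho(\Gamma)$ is Zariski connected and semisimple, and that no nonzero vector of $\mathbb R^d$ has bounded orbit. Let $\Gamma$ act by $C^\infty$ diffeomorphisms on a closed manifold $M$ of any dimension. Let $H:X\to M$ be measurable and almost everywhere equivariant, with $H_*m$ expanding on average.*

*Then $H$ agrees almost everywhere with a $C^\infty$ map on $X\setminus Z$, where $Z$ is a finite union of proper closed invariant subgroups. If $\rho$ is irreducible over $\mathbb Q$, then $Z$ is finite. If $\dim M=d$ and $H_*m$ is absolutely continuous, $Z$ can be chosen so that this map is a local diffeomorphism.*

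The next corollary produces, for smooth actions, the toral pieces predicted by Fisher and Melnick [FMe, Conjecture 3.6].

**Corollary C.** *Let a lattice in $\mathrm{SL}(n,\mathbb R)$, $n\ge3$, act by $C^\infty$ diffeomorphisms on a closed $n$-manifold. Only finitely many ergodic invariant probabilities give positive entropy to some element. Each satisfies the conclusion of Theorem A with $Z$ finite. If $n\ge4$ and some element has positive topological entropy, there is at least one such probability.*

The last corollary is the $C^\infty$ version of [KR1].

**Corollary D.** *Let a finite-index subgroup of $\mathrm{SL}(n,\mathbb Z)$, $n\ge3$, act by $C^\infty$ diffeomorphisms on $\mathbb T^n$ with standard homotopy data. Assume that it preserves an ergodic probability whose support is not contained in a ball, or that the action lifts to $\mathbb R^n$. Let $h$ be the semiconjugacy to the linear action on a finite-index subgroup. Then there is a finite set $Z$ such that $h:h^{-1}(\mathbb T^n\setminus Z)\to\mathbb T^n\setminus Z$ is a $C^\infty$ diffeomorphism.*

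Theorem A does not settle the whole smooth problem. Representations that are not sum-free, such as those arising from nonabelian nilmanifolds or from quotients of semisimple groups, are not covered.

### 1.3. Method

We approximate $H$ by a map that is defined near a Lusin set and is nearly equivariant. Expansion shows that a random orbit along which the approximation is wrong is unlikely to make it right later. Quantitative equidistribution then yields a second approximation, defined at every point of an open set to which the walk returns. The set where this second approximation is wrong is small and nearly invariant, so the spectral gap forces it to be null. This gives continuity (§3), and a Sobolev estimate gives smoothness (§4). Section 5 constructs the measurable model.

The drift function in §2 follows Eskin and Margulis [EM]. The use of frequency expansion in §4 is related to the work of DeWitt and Dolgopyat [DD]. In §5.3, the idea of computing the law of a displaced center and making the change of charts constant by ergodicity comes from [RW1], with roots in [KS]. Here it is applied only along stable manifolds, where smooth charts exist.

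## 2. Random walk estimates

Sections 2–4 are in the setting of Theorem B. Write $y_t=\gamma_ty$ and $Pf(y)=\mathbb Ef(y_1)$. The positive constants $C,c$ may change from line to line.

Let $\mathcal R$ be the $\mathbb Z$-span of $\rho(\Gamma)$. The group $\Gamma$ acts on the torus $\widehat X=\operatorname{Hom}(\mathcal R,\mathbb R/\mathbb Z)$ by $(\gamma f)(b)=f(b\rho(\gamma))$. For $a\in\mathbb Z^d\setminus\{0\}$, the homomorphism
$$X\to\widehat X,\qquad y\mapsto(b\mapsto a\cdot by)$$
is equivariant. Let $\delta_a(y)$ be the distance from the image of $y$ to $0$ in a fixed flat metric. Put
$$\delta^Q=\min_{0<|a|\le Q}\delta_a,\qquad Z_Q=\{\delta^Q=0\}.$$
The function $\delta^Q$ is $CQ$-Lipschitz. The set $Z_Q$ is a finite union of proper closed invariant subgroups, and it is finite if $\rho$ is $\mathbb Q$-irreducible.

We use three known results.

**(F1) Spectral gap** [BG]. The norm $\theta$ of $P$ on the mean-zero functions in $L^2(X)$ is less than $1$. The criterion of [BG] applies because $\Gamma$ does not act through a virtually abelian group on any nontrivial factor torus.

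**(F2) Furstenberg's theorem** [BQ, Chapter 4]. Consider a real representation of $\Gamma$ with connected semisimple Zariski closure and no nonzero bounded orbit. For some $\lambda_0>0$,
$$\mathbb P\big(|\gamma_nv|\ge e^{\lambda_0n}|v|\big)\to1\quad\text{uniformly in }v\ne0.$$
This applies to the dual of $\rho$. It also applies to the Lie algebra of $\widehat X$, which is a quotient of $d$ copies of $\rho$.

**(F3) Quantitative equidistribution** (He–de Saxcé [HS, Theorem 1.1], extending [BFLM]). Let $a\ne0$, $0<\varepsilon<1/2$ and $t\ge C\log(|a|/\varepsilon)$. If $|\mathbb Ee^{2\pi i a\cdot y_t}|\ge\varepsilon$, then $y$ is within $Ce^{-ct}$ of $q^{-1}\mathbb Z^d+(a\mathcal R)^\perp$ for some integer $1\le q\le(|a|/\varepsilon)^C$. In particular,
$$\delta_{qa}(y)\le Cq|a|e^{-ct}.$$

**Lemma 2.1.** *There are $s,C,c>0$ with the following properties.*

(a) *For $y\notin Z_Q$,*
$$\mathbb P(\delta^Q(y_t)\le\varepsilon)\le CQ^d\varepsilon^s\big(e^{-ct}\delta^Q(y)^{-s}+1\big).$$

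(b) *Let $Y\subset X$ be measurable and $0<r<1/2$. If $t\ge C\log(1/r)$, $Q\ge r^{-C}$ and $\delta^Q(y)\ge Qe^{-ct}$, then*
$$\mathbb P(\operatorname{dist}(y_t,Y)\ge r)\le m(X\setminus Y)+r.$$

(c) *Every proper closed invariant subset of $X$ lies in some $Z_Q$.*

*Proof.* (a) By (F2), for some $k$ we have $\mathbb E\log(|\gamma_kv|/|v|)\ge1$ for all nonzero $v$ in the Lie algebra of $\widehat X$. For small $s$ this gives $\mathbb E|\gamma_kv|^{-s}\le\theta_1|v|^{-s}$ with $\theta_1<1$. Hence $f=\operatorname{dist}(\cdot,0)^{-s}$ satisfies $P^kf\le\theta_1f+C$ on $\widehat X$, and also $Pf\le Cf$. Iterate, apply Markov's inequality, and sum over $a$.

(b) By mollification there is a smooth $f$ with
$$1_Y\le f\le1_{\{\operatorname{dist}(\cdot,Y)<r\}},\qquad|\hat f(a)|\le C(r|a|)^{-d-1}.$$
Choose $R=r^{-O(1)}$ so that the frequencies $|a|>R$ contribute at most $r/2$ to $\mathbb Ef(y_t)$. Apply (F3) with $\varepsilon=r/(2(3R)^d)$. It shows that the frequencies $0<|a|\le R$ also contribute at most $r/2$.

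(c) Let $Y$ be a ball at positive distance from the invariant set. Take $r$ smaller than both this distance and $m(Y)$, and take $Q=r^{-C}$. By (b) with $t$ large, the orbit of any $y\notin Z_Q$ comes within $r$ of $Y$. So $y$ is not in the invariant set. ∎

We use the Euclidean distance on $M\subset\mathbb R^N$. Fix $L\ge1$ such that each $\gamma\in S^n$ is $e^{Ln}$-bi-Lipschitz on $X$ and on $M$, and extends to a smooth map of $\mathbb R^N$ whose first two derivatives are bounded by $e^{Ln}$.

Given $\lambda,\kappa>0$, call $x\in M$ **$n$-expanding** if all distinct $x_1,x_2\in M$ within $e^{-2Ln}$ of $x$ satisfy
$$\mathbb P\big(|\gamma_nx_1-\gamma_nx_2|<e^{\lambda n}|x_1-x_2|\big)\le e^{-\kappa n}.$$

**Lemma 2.2.** *For suitable $\lambda,\kappa>0$ and all large $n$, the point $H(y)$ is $n$-expanding for all $y$ outside a set of measure at most $e^{-\kappa n}$.*

*Proof.* Let $f(y)$ be the integrand of (E) at $H(y)$. It is bounded. Define $\lambda$ by $\int f\,dm=4\lambda k$. For every $y$ and every unit vector $w$, Azuma's inequality gives
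$$\log|D_{H(y)}\gamma_{jk}\,w|\ge\sum_{i<j}f(y_{ik})-\lambda jk/2$$
outside an event of probability $e^{-cj}$.

By (F1) and perturbation of a simple isolated eigenvalue, the self-adjoint operator $e^{-sf/2}P^ke^{-sf/2}$ has norm $1-4\lambda ks+O(s^2)$. The exponential Markov inequality therefore gives $\sum_{i<j}f(y_{ik})\ge3\lambda jk$ outside a set of $m\otimes\mathbb P$-measure $Ce^{-cj}$.

Now apply Markov's inequality in $y$. Outside an exponentially small set of $y$, each unit vector $w$ satisfies $|D_{H(y)}\gamma_nw|\ge e^{2\lambda n}$ except with exponentially small probability. Finally, for $x_1,x_2$ within $e^{-2Ln}$ of $x$, Taylor's formula gives
$$|\gamma_nx_1-\gamma_nx_2|\ge\big(|D_x\gamma_nw|-Ce^{-Ln}\big)|x_1-x_2|,$$
where $w\in T_xM$ is a unit vector depending only on $x,x_1,x_2$. ∎

## 3. Continuity on an open set

Let $X_0$ be an invariant conull set on which $H$ is exactly equivariant. We first improve Lusin's theorem to a polynomial estimate.

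**Lemma 3.1.** *There is $C_0$ such that for every large integer $\ell$ there is $Y_\ell\subset X_0$ with $m(X\setminus Y_\ell)\le e^{-\ell}$ and*
$$y,y'\in Y_\ell,\quad|y-y'|\le e^{-C_0\ell}\quad\Longrightarrow\quad|Hy-Hy'|\le e^{-10L\ell}.$$

*Proof.* Say that $Y\subset X_0$ has type $(\varepsilon,r,\eta)$ if $m(Y^c)\le\varepsilon$ and points of $Y$ at distance at most $r$ have images at distance at most $\eta$. Put $\varepsilon_0=1/1000$. Choose $j$ with $9\theta^{2j}\le1/20$. Then choose a large $k$ with $\lambda k\ge Lj+1$ and $e^{-\kappa k}\le\varepsilon_0$. We use two operations.

*Improving the measure.* Suppose $\varepsilon\le1/200$, and put $Y'=\{y\in X_0:P^j1_{Y^c}(y)<1/3\}$. By (F1),
$$m(X\setminus Y')\le9(\varepsilon^2+\theta^{2j}\varepsilon)\le\varepsilon/10.$$
Any two points of $Y'$ are sent into $Y$ by a common element of $S^j$. So $Y'$ has type $(\varepsilon/10,\,re^{-Lj},\,\eta e^{Lj})$.

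*Improving the modulus.* Suppose $\varepsilon=\varepsilon_0$ and $\eta\le e^{-2Lk}$. Let $Y'$ consist of the $y\in Y$ such that $Hy$ is $k$-expanding and $P^k1_{Y^c}(y)<1/3$. Given $y,y'\in Y'$ within $re^{-Lk}$, some element of $S^k$ sends both into $Y$ and expands $|Hy-Hy'|$ by $e^{\lambda k}$. So $Y'$ has type $(5\varepsilon_0,\,re^{-Lk},\,\eta e^{-\lambda k})$.

The second operation followed by the first turns type $(\varepsilon_0,r,\eta)$ into type $(\varepsilon_0,re^{-L(k+j)},\eta/e)$. Lusin's theorem gives a set of type $(\varepsilon_0,r_0,e^{-2Lk})$ for some $r_0>0$. Apply the combined operation $\lceil L(10+j)\rceil\ell$ times, and then the first operation $\ell$ times. ∎

**Proposition 3.2.** *There are arbitrarily large $n$, and corresponding $Q,\varepsilon>0$, such that the open sets $O_i=\{\delta^Q>i\varepsilon\}$ have the following properties.*

(a) *$\mathbb P(y_n\in O_9)\ge0.99$ for $y\in O_1$. Every orbit outside $Z_Q$ meets $O_9$.*

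(b) *After modification on a null set, $H$ is Hölder continuous on $O_2$.*

(c) *$\mathbb P(|D_{Hy}\gamma_nw|\ge4|w|)\ge0.99$ for all $y\in O_2$ and $w\in T_{Hy}M$.*

*Proof.* Let $\ell$ be a large integer and set
$$Q=e^{\ell^2},\qquad\varepsilon=e^{-\ell^3},\qquad T_0=\ell^4,\qquad n=\ell^5,\qquad T=\ell^8.$$
All $o(1)$ terms refer to $\ell\to\infty$ and are uniform in the points involved. Part (a) follows from Lemma 2.1(a).

**Step 1: a first approximation.** Let $Y$ be the set of $y$ such that $Sy\subset Y_\ell$ and $Hy$ is $\ell$-expanding. Then $m(Y^c)\le e^{-c\ell}$. Put $r=e^{-(C_0+1)\ell}$, and call $y$ *covered* if $\operatorname{dist}(y,Y)<r$.

For covered $y$, choose measurably $z(y)\in Y$ within $r$ of $y$, with $z(y)=y$ on $Y$. Put $H_1(y)=H(z(y))$. This point is $\ell$-expanding. Whenever the points involved are covered, Lemma 3.1 gives
$$|sH_1(y)-H_1(sy)|\le e^{-10L\ell},\qquad|H_1(y)-H_1(y')|\le e^{-10L\ell}\tag{3.1}$$
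for $s\in S$ and $|y-y'|\le r$.

Put $\eta=e^{-4L\ell}$. Call $y\in X_0$ *tracked* if it is covered and $|Hy-H_1y|\le\eta$. We claim that if $y\in X_0$ is not tracked, then
$$\mathbb P(y_0,\dots,y_\ell\text{ are covered and }y_\ell\text{ is tracked})\le e^{-\kappa\ell}.\tag{3.2}$$
On this event, (3.1) gives $|\gamma_\ell H_1y-H_1y_\ell|\le\ell e^{-9L\ell}\le\eta$. Hence $|\gamma_\ell Hy-\gamma_\ell H_1y|\le2\eta$. If $|Hy-H_1y|>e^{-2L\ell}$, this contradicts the bi-Lipschitz bound. If $\eta<|Hy-H_1y|\le e^{-2L\ell}$, it has probability at most $e^{-\kappa\ell}$, because $H_1y$ is $\ell$-expanding. This proves (3.2).

**Step 2: control outside a very small set.** Let
$$\Xi=\{P^T1_{Y^c}>1/\ell\}\cup(X\setminus X_0).$$
By (F1) and Chebyshev's inequality, $m(\Xi)\le4\ell^2\theta^{2T}\le e^{-c\ell^8}$.

Fix $y\in O_1\setminus\Xi$. Each of the following events has probability $1-o(1)$.

- All $y_t$ with $T_0\le t\le T$ are covered. This follows from Lemma 2.1(b) and a union bound.
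- The point $y_T$ lies in $Y$, and hence is tracked.
- There is no multiple $t<T$ of $\ell$ for which $y_t$ is untracked, $y_t,\dots,y_{t+\ell}$ are covered, and $y_{t+\ell}$ is tracked. This follows from (3.2).

Working backwards from $T$, we obtain
$$\mathbb P\big(y_t\text{ is tracked for all }t\in\ell\mathbb Z\cap[T_0,T]\big)=1-o(1).\tag{3.3}$$

Fix also $x_1,x_2\in M$ and $t'\in\ell\mathbb Z\cap[n,T]$. With probability $1-o(1)$, the following implication holds:

> $(*)$ If $\gamma_tx_1$ and $\gamma_tx_2$ are within $e^{-3L\ell}$ of $Hy_t$ for all $t\in\ell\mathbb Z\cap[T_0,t']$, then $|\gamma_{t'}x_1-\gamma_{t'}x_2|\ge e^{\lambda t'/2}|x_1-x_2|$.

Indeed, at a tracked time both points are then within $e^{-2L\ell}$ of the $\ell$-expanding point $H_1y_t$. The next $\ell$ steps fail to expand their distance by $e^{\lambda\ell}$ with conditional probability at most $e^{-\kappa\ell}$. If there is no such failure, the total factor is at least $e^{-LT_0+\lambda(t'-T_0)}\ge e^{\lambda t'/2}$.

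We draw two consequences. First take $t'=n$. For $y\in O_1\setminus\Xi$ and $x_1,x_2$ within $e^{-2Ln}$ of $Hy$, the hypothesis of $(*)$ holds automatically. Therefore
$$\mathbb P\big(|\gamma_nx_1-\gamma_nx_2|\ge4|x_1-x_2|\big)\ge0.99.\tag{3.4}$$

Next put $r'=e^{-\ell^7}$ and take $t'=\ell^6$. Let $y,y'\in O_1\setminus\Xi$ be within $r'$. Then $|y_t-y'_t|\le r$ for $t\le t'$. At times when both points are tracked, (3.1) gives $|Hy_t-Hy'_t|\le3\eta$. Apply (3.3) to both points, and $(*)$ to the pair $Hy,Hy'$. This gives $|Hy-Hy'|\le3\eta e^{-\lambda\ell^6/2}$. Thus
$$y,y'\in O_1\setminus\Xi,\quad|y-y'|\le r'\quad\Longrightarrow\quad|Hy-Hy'|\le e^{-10Ln}.\tag{3.5}$$

**Step 3: removing the small set.** The set $S^n\Xi$ has measure at most $|S|^ne^{-c\ell^8}$. This is less than the measure of a ball of radius $r'^2$. So for *every* $y\in O_2$ we can choose, measurably, a point $z'(y)\notin S^n\Xi$ within $r'^2$ of $y$. Put $H_2(y)=H(z'(y))$.

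Suppose $\gamma\in S^n$ and $y,\gamma y\in O_2$. Then $\gamma z'(y)$ and $z'(\gamma y)$ lie in $O_1\setminus\Xi$ and are within $r'$ of each other. By (3.5),
$$|\gamma H_2(y)-H_2(\gamma y)|\le e^{-10Ln}.\tag{3.6}$$

Put $\eta'=e^{-4Ln}$ and
$$B=\{y\in O_2\cap X_0:|Hy-H_2y|>\eta'\}.$$
By (3.5), $B\subset\Xi$. For $y\in B$, we have $|\gamma_nHy-\gamma_nH_2y|>2\eta'$ with probability at least $0.99$. This follows from (3.4) at $z'(y)$ if $|Hy-H_2y|\le e^{-2Ln}$, and from the bi-Lipschitz bound otherwise. Together with (a) and (3.6), it gives $P^n1_B\ge0.98$ on $B$. Hence
$$0.98\,m(B)\le\langle P^n1_B,1_B\rangle\le m(B)^2+\theta^nm(B).$$
Since $m(B)+\theta^n=o(1)$, we conclude that $m(B)=0$. Remove $\Gamma B$ from $X_0$.

**Step 4: conclusion.** Let $\omega$ be the modulus of continuity of $H$ on $O_2\cap X_0$. Step 3 and (3.5) give $\omega(r'/2)\le3\eta'$.

Let $y,y'\in O_2\cap X_0$ be within $r'/2$. Then (3.4) at $z'(y)$ applies to the pair $Hy,Hy'$. By (a), some $\gamma\in S^n$ sends both $y$ and $y'$ into $O_2$ and expands $|Hy-Hy'|$ by $4$. Thus
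$$\omega(t)\le\tfrac14\,\omega(e^{Ln}t)\qquad(t\le r'/2),$$
which proves (b).

Every value of the continuous extension of $H$ to $O_2$ is within $2\eta'$ of a value of $H_2$. So in (3.4) we may take $x_1=Hy$ and let $x_2$ tend to $x_1$ in the direction $w$. Since $S^n$ is finite, this proves (c). ∎

## 4. Smoothness: proof of Theorem B

Write $W^s$ for the $L^2$ Sobolev space on $X$. A *symbol* will mean a smooth function $\sigma$ on $\mathbb R^d$ that vanishes near $0$ and is homogeneous of degree $0$ near infinity. Let $\sigma(D/R)$ be the Fourier multiplier $\sigma(\xi/R)$. Its kernel is $O(R^{-\infty})$ at any fixed distance from the diagonal. We call this property *pseudolocality*.

**Lemma 4.1.** *Let $s>0$ and $0<\beta<1$. Let $u\in W^s\cap C^\beta$ be vector-valued, let $f$ be smooth, and let $\sigma$ be a symbol. Then*
$$\|\sigma(D/R)(f\circ u)-Df(u)\,\sigma(D/R)u\|_2=O(R^{-s-\beta}).$$

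*Proof.* Let $\Delta_ju$ be the Littlewood–Paley pieces of $u$. Let $J_j$ be the smooth truncation of $J=Df(u)$ to frequencies below $2^{j-3}$. The Bony–Meyer paralinearization theorem ([Me]; [BCD, §2.8]) states that
$$f\circ u-\sum_jJ_j\Delta_ju\in W^{s+\beta}.$$
The image of this remainder under $\sigma(D/R)$ has norm $O(R^{-s-\beta})$.

Only terms with $2^j\ge cR$ contribute to the rest. We have $\|J-J_j\|_\infty\le C2^{-j\beta}$ and $\|\nabla J_j\|_\infty\le C2^{j(1-\beta)}$. On frequencies comparable to $2^j$, the operator $\sigma(D/R)$ is convolution with a kernel whose first absolute moment is $O(2^{-j})$. Therefore
$$\|\sigma(D/R)(J_j\Delta_ju)-J\,\sigma(D/R)\Delta_ju\|_2\le C2^{-j\beta}\|\Delta_ju\|_2\le C2^{-j(s+\beta)}.$$
Sum over $2^j\ge cR$. ∎

Fix the data of Proposition 3.2. By (F2), we may take $n$ so large that
$$\mathbb P\big(|\rho(\gamma_n)^{-\mathsf T}\xi|>2|\xi|\big)\ge0.99\quad\text{for all }\xi\ne0.$$
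By compactness of the sphere, there are finitely many real even symbols $\sigma_i$ and sets $S_i\subset S^n$ with these properties:

- each $\sigma_i$ vanishes for $|\xi|\le1$;
- $\sum\sigma_i^2\le1$, with equality for $|\xi|\ge2$;
- $\mathbb P(\gamma_n\in S_i)\ge0.99$;
- for $\gamma\in S_i$, the symbol $\sigma_i^\gamma(\xi)=\sigma_i(\rho(\gamma)^{\mathsf T}\xi)$ is supported in $\{|\xi|\ge2\}$.

Let $u=\chi H$, where $\chi$ is smooth, supported in $O_3$, and equal to $1$ on $O_4$. Then $u\in C^\beta\subset W^{\beta/2}$ for some $0<\beta<1$. We show that $u\in W^s$ implies $u\in W^{s+\beta/2}$.

Assume $u\in W^s$. Write $\approx$ for equality up to an error of $L^2$ norm $O(R^{-s-\beta})$ on the indicated set. Put
$$u_i=\sigma_i(D/R)u,\qquad\mathcal E^2=\sum_i\|u_i\|^2_{L^2(O_5)}.$$
For $y\in O_5$, let $w_i(y)$ be the orthogonal projection of $u_i(y)$ onto $T_{Hy}M$.

Extend each $\gamma\in S^n$ to a smooth map $f_\gamma$ of $\mathbb R^N$ which, near $M$, is the nearest-point projection followed by $\gamma$. Then $u\circ\gamma=f_\gamma\circ u$ on $O_4\cap\gamma^{-1}O_4$. Lemma 4.1 and pseudolocality give $u_i\approx w_i$ on $O_5$ (take $\gamma=e$). They also give
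$$D_{Hy}\gamma\,w_i(y)\approx(\sigma_i^\gamma(D/R)u)(\gamma y)\quad\text{on }O_5\cap\gamma^{-1}O_9.\tag{4.1}$$

For each $i$ and each $y\in O_5$, the three conditions
$$\gamma_n\in S_i,\qquad y_n\in O_9,\qquad|D_{Hy}\gamma_nw_i(y)|\ge4|w_i(y)|$$
hold together with probability at least $0.97$. Square, average over $\gamma_n$, integrate over $O_5$, and sum over $i$. By (4.1) and invariance of $m$,
$$3\mathcal E\le\max_{\gamma\in S^n}\Big(\sum_{i:\,\gamma\in S_i}\|\sigma_i^\gamma(D/R)u\|_{L^2(O_9)}^2\Big)^{1/2}+O(R^{-s-\beta}).\tag{4.2}$$

Let $v=\sum_j\sigma_j(D/R)(1_{O_5}u_j)$. Plancherel's theorem gives $\|v\|_2\le\mathcal E$. For $\gamma\in S_i$ we have $\sigma_i^\gamma=\sigma_i^\gamma\sum_j\sigma_j^2$. By pseudolocality, $\sigma_i^\gamma(D/R)u\approx\sigma_i^\gamma(D/R)v$ on $O_9$. Since $\sum_i(\sigma_i^\gamma)^2\le1$, the right side of (4.2) is at most $\mathcal E+O(R^{-s-\beta})$. Hence
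$$\mathcal E=O(R^{-s-\beta}).$$

Let $\chi_1$ be smooth and supported in $O_5$. Lemma 4.1, applied to the product of $\chi_1$ and $u$, gives $\sigma_i(D/R)(\chi_1u)\approx\chi_1u_i\approx0$ on $X$. So $\chi_1u\in W^{s+\beta/2}$. Every point of $O_2$ is sent into $O_5$ by some $\gamma$, and near that point $H=\gamma^{-1}\circ H\circ\gamma$. Smooth compositions preserve $W^{s+\beta/2}\cap L^\infty$ locally. Thus $u\in W^{s+\beta/2}$, as claimed.

By induction, $H$ is smooth on $O_4$. By Proposition 3.2(a) and equivariance, it has a smooth version on $X\setminus Z_Q$.

Finally, suppose $\dim M=d$ and $H_*m$ is absolutely continuous. By Sard's theorem the critical set of $H$ is null. Its union with $Z_Q$ is a proper closed invariant set, so Lemma 2.1(c) places it in some $Z_{Q'}$. This proves Theorem B. ∎

## 5. The measurable model

We now assume that $\mu$ is absolutely continuous and $\pi$ is sum-free, as in Theorem A.

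The representation $\pi$ has no trivial summand, so (F2) applies to it by Borel density. The frames in (1.1) and their inverses are bounded on a set of measure close to $1$. For large $k$, the integrand of (E) is therefore at least $\lambda_0k/2$ on a set of measure close to $1$. It is at least $-Lk$ everywhere. Hence **(E) holds**. The same argument applies to every finite-index subgroup and each of its ergodic components.

### 5.1. Jets and suspension

Let $A$ be the identity component of a maximal split torus. Write $V^\chi$ for the weight spaces, $V^{[\chi]}=\bigoplus_{t>0}V^{t\chi}$, and $\chi(b)$ for $\chi(\log b)$.

The kernels of the roots and weights form a hyperplane arrangement. Fix a finite symmetric set $\mathcal A\subset A$ consisting of points of the chambers and of the codimension-one faces, and meeting each of these. For $b\in\mathcal A$ put
$$V_b=\bigoplus_{\chi(b)<0}V^\chi,$$
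and let $N_b<G$ be generated by the root groups with $\alpha(b)<0$. By the rank assumption, $b$ is nontrivial in every simple factor. So $N_b$ and $N_{b^{-1}}$ generate $G$. By the Howe–Moore theorem, $b$ is mixing in every ergodic probability-preserving $G$-action.

Let $\lambda_*$ and $\lambda^*$ be the smallest and largest nonzero values of $|\chi(b)|$, over weights $\chi$ and $b\in\mathcal A$. Fix an integer $r$ with $(r-1)\lambda_*>2\lambda^*$. An integer $k\gg r$ is chosen below.

The theorem of Fisher and Margulis [FMa] states that a log-integrable cocycle over an ergodic probability-preserving $\Gamma$-action, with values in any real algebraic group, is cohomologous to a homomorphism of $G$ times a commuting compact-valued cocycle. Apply it to the cocycle of $k$-jets. Reductive subgroups of the jet group are conjugate into $\mathrm{GL}(V)$. We therefore obtain:

- a compact group $K<\mathrm{GL}(V)$ commuting with $\pi(G)$;
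- a measurable principal $K$-bundle $\mathcal F_0\to(M,\mu)$ of invertible $k$-jets $\varphi:(V,0)\to M$, invariant under $\varphi\mapsto\gamma\circ\varphi\circ\pi(\gamma)^{-1}$.

Passing to an ergodic component and shrinking $K$, we may assume that the Haar lift of $\mu$ to $\mathcal F_0$ is ergodic.

Let $(\mathcal M,\hat\mu)$ and $(\mathcal F,\nu)$ be the suspensions $(G\times M)/\Gamma$ and $(G\times\mathcal F_0)/\Gamma$. They are ergodic $G$-spaces over $G/\Gamma$. Regard $[g,\varphi]\in\mathcal F$ as the jet $v\mapsto[g,\varphi(\pi(g)^{-1}v)]$. Thus a point $\varphi\in\mathcal F$ is a jet from $V$ into a fiber of $\mathcal M$, and
$$h\varphi=h\circ\varphi\circ\pi(h)^{-1}\qquad(h\in G).$$

Identify the fibers with $M$ using a fundamental domain for which the word length of the return cocycle, maximized over any compact subset of $G$, is integrable [LMR, FMa]. The ergodic theorem gives the following bounds along almost every $b$-orbit.

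- The jet $b^n\varphi$ and its inverse have size $e^{o(n)}$.
- Elements of a fixed compact subset of $G$ have $C^{k+1}$ norm $e^{o(n)}$ on the $n$th fiber.
- The map $b^{-n}$ has $C^{r+1}$ norm $O(e^{Cn})$ on the $n$th fiber, with $C$ independent of $k$.

Pesin theory applies fiberwise [BP, BRW2, LY]. We use the stable manifolds $W_b(x)$ and the absolute continuity of their laminations. We also use that, since $\mu$ is absolutely continuous, the conditional measures of $\hat\mu$ on stable manifolds are equivalent to leaf volume.

### 5.2. Charts along stable manifolds

Let $\bar\varphi$ be the polynomial representative of $\varphi$ in exponential coordinates.

**Lemma 5.1.** *Let $k$ be large. For $b\in\mathcal A$ and almost every $\varphi$, the differentials of $b^{-n}\circ\overline{b^n\varphi}\circ\pi(b)^n$ converge along $V_b$. The limit is a $C^{r-1}$ isomorphism $\Phi^b_\varphi$ from the bundle $V_b\times V\to V_b$ onto the fiberwise tangent bundle of $\mathcal M$ restricted to $W_b(\varphi(0))$. Over $0$ it equals $D_0\varphi$. Moreover:*

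(a) *$\Phi^b_{h\varphi\kappa}=h\circ\Phi^b_\varphi\circ\pi(h)^{-1}\kappa$ for $h\in AN_b$ and $\kappa\in K$;*

(b) *$\Phi^b_\varphi=\Phi^{b'}_\varphi$ over $V_b\cap V_{b'}$.*

*Proof.* The maps $b^{-1}\circ\overline{b^{n+1}\varphi}\circ\pi(b)$ and $\overline{b^n\varphi}$ have the same $k$-jet at $0$. So at $v\in V_b$, the $r$-jets of consecutive terms of our sequence differ by
$$O\big(e^{Cn}(e^{-\lambda_*n}|v|)^{k+1-r}\big),$$
with $C$ independent of $k$. This is summable for large $k$. The same estimate for $1$-jets shows that
$$\Phi^b_\varphi\text{ differs from }D\bar\varphi\text{ by at most }C(\varphi)|v|^k\text{ over small }v\in V_b.\tag{5.1}$$

These estimates also show that the base map of $\Phi_\varphi^b$ sends small $v$ into the local stable manifold. It is an immersion at $0$, and the dimensions agree. So $\Phi_\varphi^b$ is an isomorphism near $0$. It is $b$-equivariant by construction. Recurrence to a set where the size of this neighborhood is bounded below makes it a global isomorphism.

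Equivariance under $K$ is clear. For $h\in AN_b$, the elements $h_n=b^nhb^{-n}$ are bounded. Conjugating $\Phi^b_{h\varphi}\circ\pi(h)$ and $h\circ\Phi^b_\varphi$ by $b^n$ gives
$$\Phi^b_{b^nh\varphi}\circ\pi(h_n)\qquad\text{and}\qquad h_n\circ\Phi^b_{b^n\varphi}.$$
Choose a sequence of times at which the constants in (5.1) are bounded for both orbits. At these times the two maps differ by $e^{-k\lambda_*n+o(n)}$ over $\pi(b)^nv$. Conjugating back loses only $e^{Cn}$. This proves (a).

In particular, both families in (b) are $b$-equivariant and satisfy (5.1). The same argument shows that they agree. ∎

### 5.3. Translations along stable manifolds

**Lemma 5.2.** *For each $b\in\mathcal A$ there is a measure-preserving action $\tau^b$ of the vector group $V_b$ on $\mathcal F$, preserving the fibers over $G/\Gamma$, such that:*

(a) *for almost every $\varphi$, the map $v\mapsto(\tau^b_v\varphi)(0)$ agrees almost everywhere with a diffeomorphism $V_b\to W_b(\varphi(0))$;*

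(b) *$AN_b$ and $K$ normalize $\tau^b$ through their linear actions on $V_b$;*

(c) *$\tau^b=\tau^{b'}$ on $V_b\cap V_{b'}$.*

*Proof.* **Step 1: changes of chart are polynomial.** Consider bundle automorphisms $p(v,u)=(f(v),B(v)u)$ of $V_b\times V$. Let $\mathcal P$ consist of those for which $p^{\pm1}$ are polynomial and the conjugates $\pi(b)^np^{\pm1}\pi(b)^{-n}$ are bounded for $n\ge0$. Conjugation expands every monomial of degree at least $r-1$ in $v$. So degrees in $\mathcal P$ are bounded, and $\mathcal P$ is a real algebraic group. It contains $K$ and $\pi(AN_b)$.

Choose a set of measure greater than $1/2$ on which the charts $\Phi^b_\varphi$ and their inverses have uniform local $C^{r-1}$ bounds. Let $\varphi,\varphi'$ be typical for this set and lie over the same stable manifold. Put $p=(\Phi^b_\varphi)^{-1}\Phi^b_{\varphi'}$.

At common return times, the conjugates of $p$ are $C^{r-1}$-bounded on a fixed neighborhood of $0$. Since $\pi(b)^nv\to0$ for every $v\in V_b$, the derivatives of $f$ and $B$ of order $r-1$ vanish everywhere. Their expanded Taylor coefficients at $0$ vanish as well. The same holds for $p^{-1}$. Hence $p\in\mathcal P$.

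**Step 2: the law of a displaced center.** For $v\in V_b$, let $\mu_v$ be the law of the point to which $\Phi^b_\varphi$ sends $v$, when $\varphi$ has law $\nu$. It is continuous in $v$ and independent of $b$. We claim that $\mu_v=\hat\mu$ for $v\in V^{[\chi]}$.

Choose $c\in\mathcal A\cap\ker\chi$, and choose $a\in\mathcal A$ in the adjacent chamber with $\chi(a)<0$. Then $V_a=V^{[\chi]}\oplus V_c$. Let $f_1,f_2$ be probability densities on the two summands. A $\hat\mu$-null set meets almost every stable leaf in a set of zero leaf volume. Hence
$$\iint\mu_{v+v'}\,f_1(v)f_2(v')\,dv\,dv'\ll\hat\mu.$$
The images of this measure under $c^n$ converge to $\hat\mu$ by mixing. They also converge to $\int\mu_vf_1(v)\,dv$, because $\pi(c)$ fixes $v$ and contracts $v'$. Since $f_1$ is arbitrary, the claim follows.

**Step 3: a transitive group.** The map $\varphi\mapsto\Phi_\varphi^b$ is injective, so we may regard $\nu$ as a measure on charts. Let $\mathcal L<\mathcal P$ be its stabilizer under right composition. This is a closed subgroup normalized by $\pi(AN_b)$. The stabilizer of $0\in V_b$ in $\mathcal L$ is exactly $K$, since two frames over the same point differ by an element of $K$.

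Fix $v\in V^{[\chi]}\subset V_b$ and $c\in\mathcal A\cap\ker\chi$. By Steps 1 and 2, for almost every $\varphi$ there is a unique coset $p(\varphi)K\subset\mathcal P$ whose elements move $0$ to $v$ and turn $\Phi_\varphi^b$ into another chart of our family. It satisfies
$$p(c\varphi)K=\pi(c)p(\varphi)\pi(c)^{-1}K.$$
Conjugation by $\pi(c)$ acts diagonally on coefficients, with positive eigenvalues. Recurrence in both time directions therefore forces $p(\varphi)$ to commute with $\pi(c)$. By ergodicity of $c$, the coset is a constant $p_vK$.

The measure $\nu p_v$ is a $c$-invariant measure on $\mathcal F$, and it projects to $\hat\mu$ by Step 2. Its average over $K$ is thus the $c$-ergodic measure $\nu$. By extremality, $\nu p_v=\nu$, that is, $p_v\in\mathcal L$.

It follows that the centralizer of $\pi(c)$ in $\mathcal L$ is transitive on $V^{[\chi]}$, which is the fixed space of $\pi(c)$ in $V_b$. So evaluation at $0$ is an $A$-equivariant surjection $\operatorname{Lie}\mathcal L\to V_b$ with kernel $\mathfrak k=\operatorname{Lie}K$. Therefore
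$$\operatorname{Lie}\mathcal L=\mathfrak k\oplus\mathfrak n,$$
where $\mathfrak n\cong V_b$ is the sum of the nonzero weight spaces. **Since $\pi$ is sum-free, $\mathfrak n$ is abelian.**

Let $\tau^b$ be the action of $\exp\mathfrak n$. Its orbit map $V_b\to V_b$ through $0$ is tangent to the identity and commutes with the contraction $\pi(b)$. So it is a diffeomorphism, which proves (a). The subspace $\mathfrak n$ is the part of $\operatorname{Lie}\mathcal L$ contracted by $\pi(b)$. It is therefore normalized by $\pi(AN_b)$ and $K$, which proves (b).

**Step 4: compatibility.** It suffices to prove (c) on each $V^{[\chi]}\subset V_b\cap V_{b'}$. Both orbit maps restrict to diffeomorphisms of $V^{[\chi]}$ tangent to the identity. Given $v\in V^{[\chi]}$, choose $v'$ so that $v$ and $v'$ have the same image under the respective orbit maps.

By Lemma 5.1(b), $\tau^b_v$ and $\tau^{b'}_{v'}$ differ by a constant $\kappa\in K$. Conjugation by $b^n$ fixes $\kappa$ and makes both translations tend to the identity. So $\kappa=e$. The map $v\mapsto v'$ is now a homomorphism tangent to the identity, and hence $v'=v$. ∎

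### 5.4. Assembling the translations

**Lemma 5.3.** *Let $\vartheta$ be an automorphism of $(\mathcal F,\nu)$ that preserves the fibers over $G/\Gamma$ and commutes with $G$. If $\vartheta$ is sufficiently close to the identity in measure, it is right translation by an element of $K$.*

*Proof.* The map $\vartheta$ is induced by a $\Gamma$-automorphism $\vartheta_0$ of $\mathcal F_0$. Put $D(\varphi)=|\varphi(0)-(\vartheta_0\varphi)(0)|$. By ergodicity, either $D=0$ almost everywhere or $D>0$ almost everywhere.

Suppose $D>0$. Let $j$ be a time at which (E) holds, and put $f=\log\min(D,\eta)$ for a small fixed $\eta$. For $\gamma\in S^j$, the coboundary $f\circ\gamma-f$ is bounded by $Lj$, so its integral is zero. Where $D\le\eta e^{-Lj}$, it equals
$$\log|D_{\varphi(0)}\gamma\,w|+O(\eta)$$
for a unit vector $w$ independent of $\gamma$. If $\vartheta$ is close to the identity, this region has measure close to $1$. Averaging over $\gamma_j$ then contradicts (E).

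So $\vartheta_0\varphi=\varphi\kappa(\varphi)$ with $\kappa(\varphi)\in K$. The function $\kappa$ is $\Gamma$-invariant, hence constant. ∎

**Lemma 5.4.** *The actions $\tau^b$ are restrictions of a single action $\tau$ of $V$, normalized by $G\times K$ through its linear action.*

*Proof.* By Lemma 5.2, $\tau_v$ is well defined for every weight vector $v$, and each group $N_a\ltimes V_a$ acts on $\mathcal F$. Two nonzero linear functionals that are not negatively proportional are both negative on some chamber. So only two kinds of relation remain to be checked:
$$[\tau_v,\tau_w]=e\quad(v\in V^\chi,\ w\in V^{-t\chi}),\qquad\quad h\tau_vh^{-1}\tau_{\pi(h)v}^{-1}=e\quad(v\in V^{-t\alpha}).$$
Here $t>0$ and $h$ lies in the root group of $\alpha$. The first relation defines $\tau$ on all of $V$, and then the second makes sense. It suffices to check both for small $v,w$ and for $h$ near $e$.

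Choose $c\in\mathcal A$ on the hyperplane $\ker\chi$, respectively $\ker\alpha$. Each left side is a word $\vartheta$ of bounded length in root elements and weight translations, all of whose roots and weights vanish at $c$.

Each letter of this word lies, together with $N_c\ltimes V_c$, in $N_a\ltimes V_a$ for one of the two chambers adjacent to $c$. So each letter normalizes $N_c\ltimes V_c$ and acts on it exactly as it does in $G\ltimes V$. The same holds with $c^{-1}$ in place of $c$. Since the word is trivial in $G\ltimes V$, the map $\vartheta$ centralizes both groups.

In particular, $\vartheta$ commutes with $G$. By Lemma 5.3 it is an element $\kappa\in K$. It commutes with $\tau^c$, so $\kappa$ fixes $V_c$ pointwise. The $G$-translates of $V_c$ span $V$, so $\kappa=e$. ∎

### 5.5. The torus

**Proposition 5.5.** *Up to a null set, $M$ is a finite disjoint union of sets $M_i$, permuted transitively by $\Gamma$, with the following property. There are a torus $X=V/\Lambda$, a finite group $F$ of affine maps of $X$ with faithful linear part, and a measure isomorphism $X/F\to M_1$. Under it, each $\gamma$ stabilizing $M_1$ is induced by an affine automorphism of $X$ with linear part in $\pi(\gamma)K$.*

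*Proof.* Since $\tau$ preserves the fibers over $G/\Gamma$, it is induced from an action of $V$ on $\mathcal F_0$ normalized by $\Gamma\times K$. Put $E=K\ltimes V$.

We first show that $E$ has an orbit of positive measure. Work in a typical fiber of $\mathcal F$, and fix $a\in\mathcal A$ in a chamber. Then $V=V_a\oplus V_{a^{-1}}$. Take a typical $\varphi$ whose center $x$ is a density point of a Pesin block.

By Lemma 5.2(a) and Fubini's theorem, the projection of the $V$-orbit of $\varphi$ contains almost all of $W_{a^{-1}}(x')$, for almost every $x'\in W_a(x)$. The local unstable leaves through points of the block near $x$ cross $W_a(x)$ transversally. By absolute continuity, the projection contains almost all of the block near $x$. So the $E$-orbit of $\varphi$ has positive measure. By ergodicity, $\mathcal F_0$ is almost everywhere a finite union of $E$-orbits, permuted transitively by $\Gamma$.

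The Lie algebra of the stabilizer is a $\Gamma$-equivariant map from $\mathcal F_0$ to a Grassmannian of $\mathfrak k\oplus V$. By Furstenberg's form of the Borel density theorem, its values are $G$-invariant subspaces. Since $V$ has no trivial summand, such a subspace is the sum of its intersections with $\mathfrak k$ and with $V$. The first intersection is zero because $K$ acts freely. The second is zero by Lemma 5.2(a), since a nonzero $G$-submodule of $V$ meets every $G$-translate of $V_a$.

Thus an orbit has the form $E/\Delta$, with $\Delta$ a lattice in $E$. By Bieberbach's theorem, $\Lambda=\Delta\cap V$ is a lattice in $V$ and $F=\Delta/\Lambda$ is finite. The projection $M_1$ of the orbit is
$$K\backslash E/\Delta=(V/\Lambda)/F.$$
An element $\gamma$ stabilizing the orbit acts by $e\Delta\mapsto\gamma(e)e_\gamma\Delta$ for some $e_\gamma\in E$. On $K\backslash E=V$ this is an affine map that normalizes $\Delta$ and has linear part in $\pi(\gamma)K$. ∎

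## 6. Proofs of Theorem A and the corollaries

**Proof of Theorem A.** Let $H:X\to M_1$ be the map given by Proposition 5.5, and let $\Gamma_1$ be the stabilizer of $M_1$. The pairs consisting of an element of $\Gamma_1$ and an affine lift to $X$ form an extension $\widetilde\Gamma$ of $\Gamma_1$ by $F$.

Let $\Gamma_2<\widetilde\Gamma$ be the subgroup whose linear parts are congruent to the identity modulo $3$. It meets $F$ trivially, so it is identified with a finite-index subgroup of $\Gamma$. By Margulis [Ma, Theorem IX.6.15], the Zariski closure of its linear part is semisimple, and $H^1(\Gamma_2,V)=0$.

The vanishing of $H^1$ implies that the identity component of the compact Lie group of cocycles $Z^1(\Gamma_2,X)$ consists of coboundaries. After moving the origin, the translation parts of $\Gamma_2$ therefore have bounded finite order. Shrinking $\Gamma_2$ by finite index, we may assume that it acts linearly and has connected Zariski closure.

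This closure lies in the Zariski closure of $\pi(G)K$. By Borel density it projects onto the noncompact factor. Since $G$ has no compact factors, it contains $\pi(G)$. So the linear action has no nonzero bounded orbit, and it is irreducible if $\pi$ is. Condition (E) was checked at the start of §5.

By Theorem B, $H$ is a local diffeomorphism outside a finite union of proper closed $\Gamma_2$-invariant subgroups. Let $Z$ be the union of their finitely many $\widetilde\Gamma$-translates. It is finite if $\pi$ is irreducible. By continuity, $H$ is $\widetilde\Gamma$-equivariant on $X\setminus Z$. Since $H$ is $F$-invariant and locally injective, $F$ acts freely there.

Suppose $H(y)=H(y')$ with $y,y'\notin Z$. There is a local diffeomorphism $f$ with $f(y)=y'$ and $H\circ f=H$. Since $X/F\to M_1$ is a measure isomorphism, $f(z)\in Fz$ for almost every $z$ near $y$. By continuity, $y'\in Fy$.

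So $H$ induces a diffeomorphism of $(X\setminus Z)/F$ onto an open set $U_1$. The measure $\mu|_{M_1}$ is equivalent to volume on $U_1$. The measures $\mu|_{M_i}$ are mutually singular, so the corresponding translates $U_i$ of $U_1$ are disjoint.

It remains to prove the last sentence of the theorem. By (1.1), the isotypic components of $\pi$ define invariant subbundles, so $\pi$ is isotypic. Hence any two weights differ by an element of the root lattice. If $\chi_1+\chi_2=\chi_3$, then the weight $\chi_2$ lies in the root lattice.

Suppose a nonzero weight $\chi$ is a sum of $j$ roots. One of these roots, $\alpha$, has $\langle\chi,\alpha\rangle>0$. Then $\chi-\alpha$ is a weight, and it is a sum of $j-1$ roots. By induction, $0$ is a weight. But then every $\pi(\gamma)$ has an eigenvalue of modulus $1$, so every $\gamma$ has a zero Lyapunov exponent. This contradicts the hypothesis. ∎

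**Proof of Corollary C.** By [BL, Theorem 1.4], an ergodic invariant probability giving positive entropy to some element is absolutely continuous. By Ruelle's inequality, its representation $\pi$ is nontrivial. Being $n$-dimensional, $\pi$ is the standard representation or its dual. Both are irreducible and sum-free, so Theorem A applies.

Distinct such measures $\mu_i$ are equivalent to volume on disjoint open sets $\Omega_i$. In particular, there are only countably many. Fix $\gamma\in\Gamma$ with an eigenvalue of modulus greater than $1$. By Pesin's formula, all the $\mu_i$ give $\gamma$ the same positive entropy.

Suppose there are infinitely many, and let $\mu_\infty$ be a weak limit of distinct ones. Entropy is upper semicontinuous for $C^\infty$ maps [N], so $\mu_\infty$ gives $\gamma$ positive entropy. Some $\mu_j$ must then have positive weight in the ergodic decomposition of $\mu_\infty$, so $\mu_\infty(\Omega_j)>0$. This is impossible, because $\Omega_j$ is open and $\mu_i(\Omega_j)=0$ for $i\ne j$.

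Existence for $n\ge4$ follows from [BL, Corollary 1.3] by taking an ergodic component. ∎

**Proof of Corollary D.** Apply [KR1, Proposition 2.1] under the first hypothesis, and [BRW1, §1] under the second. We obtain a semiconjugacy $h$ homotopic to the identity, and an absolutely continuous invariant probability $\mu$ with $h_*\mu=m$. By [KR2], applied to a Cartan subgroup, $h$ is a measure isomorphism and all its fibers are connected.

The entropy is positive, so $\pi$ is the standard representation or its dual, and (E) holds. Apply Theorem B to $H=h^{-1}$. It shows that $H$ is a local diffeomorphism outside a finite set $Z$. By continuity, $h\circ H=\mathrm{id}$ there.

For $y\notin Z$, the point $H(y)$ is therefore isolated in the connected fiber $h^{-1}(y)$. So it is the whole fiber. Thus $H$ is a smooth inverse of $h$ over $\mathbb T^n\setminus Z$. ∎
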